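\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bs}{\backslash}

\title{Subexponential lattice growth in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small {\bf Abstract:} We prove that a simple real Lie group of rank at least two has at most $\exp(v/(\log v)^\beta)$ conjugacy classes of lattices of covolume at most $v$, for an explicit $\beta>0$ and all large $v$. The congruence subgroup property is not assumed. In particular, every lattice in such a group has subexponential subgroup growth.

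The proof adapts the method of Greb\'ik and Recke for Poisson-Voronoi percolation. Walls between points of a low-intensity Poisson process, together with property~(T), produce a very sparse cluster that is invariant under the lattice and gives a short description of it.}
\end{quote}

\section{Introduction}

\emph{Lattice growth} measures how many finite volume quotients a Lie group has. Let $G$ be a connected simple real Lie group with a fixed Haar measure. The \emph{covolume} of a lattice $\Lambda\subset G$ is the volume of $\Lambda\bs G$. We study
\[
L_G(v):=\#\big\{\text{conjugacy classes of lattices in $G$ of covolume at most } v\big\}.
\]
By a theorem of Wang \cite{W72}, this number is finite unless $G$ is locally isomorphic to $\SL_2(\R)$ or $\SL_2(\mathbb C)$.

The problem of estimating $L_G(v)$ and its variants has been considered in \cite{BGLM02,G04,B07,BL12}, and it includes the problem of subgroup growth for each lattice \cite{LS03}. In higher rank, Belolipetsky and Lubotzky \cite{BL12} showed that $L_G(v)\ge v^{c\log v}$. They proved an upper bound of the same form assuming Serre's congruence subgroup conjecture and the Margulis--Platonov conjecture. The general unconditional upper bounds have the form $v^{Cv}$ \cite{G04}, and the sublinear bound on the number of generators in \cite{FMW23} improves this at best to $v^{o(v)}$. To our knowledge, even an exponential upper bound has been open, already for the subgroups of one cocompact lattice in $\SL_n(\R)$ defined by a division algebra. Our main result, proved in Section~\ref{sec:count}, gives a subexponential one.

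\begin{theorem}[Subexponential lattice growth]\label{main}
Let $G$ be a connected simple real Lie group with trivial center and real rank $r\ge2$. Let $0<\beta<\beta_r:=3(r-1)^2/r-1$. Then, for all sufficiently large $v$,
\[
L_G(v)\le \exp\big(v/(\log v)^\beta\big).
\]
\end{theorem}

For example, $\beta_2=1/2$ and $\beta_3=3$. The rank assumption cannot be dropped: for $n\geq 4$, there are at least $v^{cv}$ hyperbolic $n$-manifolds of volume at most $v$ when $v$ is large \cite{BGLM02}.

\begin{remark}[The congruence subgroup problem]
Theorem~\ref{main} does not reach the conjectured bound $v^{C\log v}$. If the two conjectures above are known for all arithmetic groups that give lattices in $G$, then \cite{BL12} is stronger. The theorem is new in the remaining cases, which include $\operatorname{PSL}_n(\R)$ and $\operatorname{PSL}_n(\mathbb C)$ for $n\ge3$ and $\operatorname{PU}(p,q)$ for $p,q\ge2$. See \cite{PR10} for the status of the conjectures. No information about non-congruence subgroups enters our proof.
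\end{remark}

\subsection{Applications to subgroup growth and to counting manifolds}
Let $s_n(\Gamma)$ be the number of subgroups of index at most $n$ in a group $\Gamma$. Finite generation gives $s_n(\Gamma)\le n^{Cn}$, and this is the right order for non-abelian free groups.

\begin{corollary}[Subexponential subgroup growth]\label{cor:subgroups}
Let $\Gamma$ be a lattice in a connected simple real Lie group with finite center and real rank $r\ge2$, and let $0<\beta<\beta_r$. Then $s_n(\Gamma)\le\exp(n/(\log n)^\beta)$ for all large $n$.
\end{corollary}

\begin{corollary}[Counting locally symmetric spaces]\label{cor:manifolds}
Let $X$ be an irreducible symmetric space of non-compact type and rank $r\ge 2$, and let $0<\beta<\beta_r$. For large $v$ there are, up to isometry, at most $\exp(v/(\log v)^\beta)$ complete connected manifolds or orbifolds of volume at most $v$ that are modelled on $X$.
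\end{corollary}

\subsection{Strategy of proof of the main result, Theorem~\ref{main}}
There are few maximal lattices \cite{B07}, so the task is to count the subgroups $\Lambda$ of one of them. We describe $\Lambda$ by a labelled graph in which each edge costs $O(\log v)$ bits. Hence we need a graph with $o(v/\log v)$ edges, for \emph{every} lattice of covolume $v$.

\medskip
{\noindent\bf The invariant cluster approach.} Greb\'ik and Recke \cite{GR25} showed that the uniqueness threshold of Poisson-Voronoi percolation vanishes at low intensity, for higher rank groups with property~(T). They combine two facts. Cells that are visible from a common point share a wall, by work of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW23}. Property~(T) turns high local connectivity into long-range order, by an argument that goes back to Lyons and Schramm \cite{LS99}. We run this scheme on $\Lambda\bs G$, with an intensity that depends on $v$. The unique unbounded cluster becomes a $\Lambda$-invariant cluster (see Theorem~\ref{thm:cluster}).

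\begin{theorem}[Sparse invariant cluster]\label{intro:cluster}
Let $G$ and $\beta$ be as in Theorem~\ref{main}. For every lattice $\Lambda$ of large covolume $v$, there is a non-empty connected $\Lambda$-invariant graph with vertices in $G$, edges of length $O(\log v)$, and at most $v/(\log v)^{1+\beta}$ orbits of edges.
\end{theorem}

{\noindent\bf Walls in higher rank.} Joining all Poisson points that lie within distance $R$ of a common point gives a graph with about $v/R^{r-1}$ edges, for a suitable Finsler metric. Polynomial savings of this kind appear in work of Fr\k{a}czyk \cite{F22} and Slutsky \cite{S26a,S26b}; see also \cite{BB25}. We need a larger saving. The wall between two points contains about $R^{r-1}$ sites, which see essentially different parts of the Poisson process. This allows an edge to be replaced by two shorter ones. Repeating the replacement raises the exponent from $r-1$ to almost $3(r-1)$.

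\medskip
{\noindent\bf Volume of balls.} The wall argument requires that balls of radius $R$ lose little volume in $\Lambda\bs G$. For fixed $R$ this follows from \cite{ABB17}, but we need $R$ to be a power of $\log v$. The balls $F_R\subset G$ in the next statement are defined in Section~\ref{sec:prelim} (see Theorem~\ref{thm:volume}).

\begin{theorem}[Volume of balls]\label{intro:volume}
For every $\eps>0$ there are $R_0,c>0$ such that the following holds for every lattice $\Lambda\subset G$ of covolume $v>1$. If $R_0\le R\le c(\log v)^{1-1/r}$, then the average volume of $yF_R$ over $y\in\Lambda\bs G$ is at least $1-\eps$ times the volume of $F_R$.
\end{theorem}

Its proof is inspired by the use of singular directions in Margulis' factor theorem \cite{M91}, which also underlies the Stuck--Zimmer theorem. The last step is a version of the criterion for almost invariant measures of Gekhtman, Machado, Solan and Yifrach \cite{GMSY26}.

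\subsection{Organization}
Section~\ref{sec:prelim} collects background and defines the random graph. Theorem~\ref{intro:volume} is proved in Section~\ref{sec:volume}. The wall argument is in Section~\ref{sec:walls}, and Theorem~\ref{intro:cluster} is deduced in Section~\ref{sec:T}. Section~\ref{sec:count} proves Theorem~\ref{main}, Section~\ref{sec:cor} proves the corollaries, and Section~\ref{sec:closing} lists questions.

\section{Poisson graphs on quotients of Lie groups}\label{sec:prelim}

We fix notation, state the known results that we use, and define the model. The group $G$ is always as in Theorem~\ref{main}. Constants $C,c>0$ may change from line to line. They never depend on the lattice or on the scale $R$.

\subsection{Lie groups and lattices}
Fix an Iwasawa decomposition $G=KAN$, with simple restricted roots $\Delta$ and closed Weyl chamber $\mathfrak a^+$. Let $M$ be the centralizer of $A$ in $K$, let $P=MAN$, and let $N^-$ be the unipotent group opposite to $N$. Let $2\rho$ be the sum of the positive roots with multiplicities, and define $\kappa(g)\in\mathfrak a^+$ by $g\in K\exp(\kappa(g))K$. We write $m$ for Haar measure, $d$ for the left-invariant Riemannian metric given by the Cartan involution and the Killing form, and $B(\eps)$ for the open $d$-ball around $1$. Set
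\[
|g|:=2\rho(\kappa(g)),\qquad F_R:=\{g\in G:|g|\le R\},\qquad b(R):=m(F_R).
\]
For a lattice $\Lambda$, put $Y:=\Lambda\bs G$. We also write $m$ for the induced measure on $Y$, and put $v:=m(Y)$ and $\mu:=m/v$. The stabilizer $\Lambda_y:=\{s\in G:ys=y\}$ of $y\in Y$ is a conjugate of $\Lambda$.

\begin{theorem}\label{thm:facts}
There are $C,\delta>0$ such that the following hold for every lattice $\Lambda$.
\begin{enumerate}
\item[(1)] The function $|\cdot|$ is $K$-bi-invariant, symmetric and subadditive, with $|g|\le Cd(1,g)$ and $\|\Ad g\|\le e^{|g|}$. For $R\ge1$ we have $b(R)\asymp R^{r-1}e^R$. If $f$ is uniform in $F_R$, then $\mathbb P(\alpha(\kappa(f))<\sigma R)\le C\sigma$ for all $\alpha\in\Delta$ and $\sigma>0$.
\item[(2)] For every $\eps>0$ there is $C_\eps$ such that, for all $g,g'\in G$ and $k$ uniform in $K$, we have $\|\kappa(gkg')-\kappa(g)-\kappa(g')\|\le C_\eps$ with probability at least $1-\eps$.
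\item[(3)] There is a compact set $Q\subset G$ containing $1$ such that every vector $\xi$ in a unitary representation of $G$ is within $C\max_{z\in Q}\|z\xi-\xi\|$ of the subspace of invariant vectors.
\item[(4)] Let $\mathcal S$ be the $L^2(\mu)$-Sobolev norm along $K$ of a suitable fixed order. It equals the $L^2$-norm on $K$-invariant functions. For real functions $\varphi,\varphi'$ on $Y$ and $g\in G$,
\[
\Big|\int\varphi(yg)\varphi'(y)\,d\mu-\int\varphi\,d\mu\int\varphi'\,d\mu\Big|\le Ce^{-\delta|g|}\mathcal S(\varphi)\mathcal S(\varphi').
\]
\item[(5)] For every $\eps>0$, $\mu\{y:\Lambda_y\cap B(\eps)\ne\{1\}\}\le C\eps^\delta$.
\item[(6)] Every lattice lies in a maximal one. For large $V$, there are at most $\exp((\log V)^2)$ conjugacy classes of maximal lattices of covolume at most $V$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), note that $e^{|g|}$ is the operator norm of $\bigwedge^{\dim N}\Ad g$. In Cartan coordinates, Haar measure has density at most $Ce^{2\rho(H)}$ on $\mathfrak a^+$, and at least $ce^{2\rho(H)}$ where all simple roots are at least $1$.

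For (2), use the proximal representations $\tau_\alpha$ whose highest weights $\chi_\alpha$ are multiples of the fundamental weights \cite{BQ16}. We may assume that $g,g'\in\exp\mathfrak a^+$. If $e$ is a unit highest weight vector, then
\[
\log|\langle\tau_\alpha(k)e,e\rangle|\le\chi_\alpha\big(\kappa(gkg')-\kappa(g)-\kappa(g')\big)\le0.
\]
The left side is finite for almost every $k$, by analyticity.

Item (3) is property~(T) \cite{BHV08}. Item (4) is the uniform decay of matrix coefficients in higher rank, see \cite{O02} and \cite[Section 3]{KS94}. Item (5) is the effective Kazhdan--Margulis theorem of \cite{GLM22}. Item (6) follows from the Kazhdan--Margulis lower bound on covolumes, arithmeticity \cite{M91} and \cite[Theorem 1]{B07}.
\end{proof}

\subsection{The Poisson graph}
Let $\ell>0$. A pair $x,x'\in G$ is a \emph{step} if $|x^{-1}x'|\le\ell$ and $\Lambda x\ne\Lambda x'$. For a finite set $\Pi\subset Y$, let $\widetilde\Pi\subset G$ be its preimage. Let $\mathcal G_\ell(\Pi)$ be the graph on $\widetilde\Pi$ whose edges are the steps. Its components are called \emph{clusters}. Two arbitrary points of $G$ are \emph{linked through} $\Pi$ if they are joined by a sequence of steps whose intermediate points lie in $\widetilde\Pi$. This property is $\Lambda$-invariant and increasing in $\Pi$.

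We will take $\Pi$ to be a Poisson process on $Y$ of intensity $\lambda m$. For $y\in Y$ and non-negative $\psi$, the Mecke equation \cite[Chapter 4]{LP17} and unfolding give
\begin{equation}\label{eq:mecke}
\mathbb E\sum_{f:\,yf\in\Pi}\psi(f)=\lambda\int_G\psi\,dm,\qquad
\mathbb E\sum_{\substack{f,f':\,yf,yf'\in\Pi\\ yf\ne yf'}}\psi(f,f')=\lambda^2\int_{G^2}\psi\,dm^{\otimes2}.
\end{equation}

\section{Volume of balls}\label{sec:volume}

We say that a statement holds \emph{at good scales} if there are $R_0,c>0$ such that it holds for all $\Lambda$ with $v>1$ and all $R$ with $R_0\le R\le c(\log v)^{1-1/r}$. Finitely many such statements hold simultaneously at good scales.

\begin{theorem}[Volume of balls]\label{thm:volume}
For every $\eps>0$, we have $\int m(yF_R)\,d\mu(y)\ge(1-\eps)b(R)$ at good scales.
\end{theorem}

If volume is lost, then many geodesic segments have the same endpoints as another one. We use these coincidences to construct an almost invariant measure supported on a small ball. Three lemmas are needed first.

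For $g$ in the open dense set $N^-P$, write $g=u(g)p(g)$ with $u(g)\in N^-$ and $p(g)\in P$. For $u\in N^-$ and $\alpha\in\Delta$, let $u_\alpha$ and $u_{2\alpha}$ be the components of $\log u$ in $\mathfrak g_{-\alpha}$ and $\mathfrak g_{-2\alpha}$. The second space may be zero.

\subsection{Stabilizers are in general position}

\begin{lemma}\label{lm:generic}
For every $\eps>0$ there is $C_1$ such that the following holds for all $\Lambda$ and $R\ge1$, and for all $y$ outside a set of $\mu$-measure at most $\eps$. If $s\in\Lambda_y\cap N^-P$, $s\ne1$ and $|s|\le5R$, then $\|u(s)_\alpha\|\ge e^{-C_1R}$ for every $\alpha\in\Delta$.
\end{lemma}

\begin{proof}
It suffices to treat one root $\alpha$. Let $\tau=\bigwedge^{\dim N}\Ad$ and let $e$ be a unit vector in $\bigwedge^{\dim N}\mathfrak n$. The stabilizer of the line $\R e$ is $P$. Let $\Psi(s)$ be the component of $\tau(s)e$ of weight $2\rho-\alpha$. This is a polynomial in $\Ad s$. For $u\in N^-$, the component of $\tau(u)e$ of weight $2\rho$ is $e$, and $\Psi(u)=d\tau(u_\alpha)e$ because $\alpha$ is simple. Hence $\Psi$ is not identically zero on $\exp\mathfrak g_{-\alpha}$, and
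\begin{equation}\label{eq:Psi}
\|\Psi(s)\|\le Ce^{|s|}\|u(s)_\alpha\|\qquad(s\in N^-P).
\end{equation}

We claim that $z\mapsto\Psi(z^{-1}sz)$ is not identically zero when $s\ne1$. Suppose that it is. The zero set of $\Psi$ is right $P$-invariant, so it contains $Ps'P$ for every conjugate $s'$ of $s$. Write $Ps'P=Pw_1P\cdots Pw_kP$ using a reduced word in the simple reflections. The closure of $Pw_iP$ is the parabolic subgroup $P\cup Pw_iP$. If some $w_i$ were the reflection in $\alpha$, the closure of $Ps'P$ would contain $\exp\mathfrak g_{-\alpha}$, which is impossible. So all conjugates of $s$ lie in the proper parabolic subgroup generated by $P$ and the other simple reflections. This contradicts the simplicity of $G$ and proves the claim.

Choose $\eps_0$ such that the measure in Theorem~\ref{thm:facts}(5) is at most $\eps/2$ for $B(\eps_0)$. Identify $G$ with the closed semialgebraic set $\Ad G$, and fix a compact semialgebraic neighborhood $B$ of $1$. The function $\Psi^*(s):=\max_{z\in B}\|\Psi(z^{-1}sz)\|$ is continuous and semialgebraic. It is positive for $s\ne1$, by the claim and analyticity. A continuous semialgebraic function on a closed semialgebraic set has polynomial growth \cite[Proposition 2.6.2]{BCR98}. Applying this to $1/\Psi^*$ gives $\Psi^*(s)\ge ce^{-C|s|}$ for $s\notin B(\eps_0)$.

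The functions $z\mapsto\Psi(z^{-1}sz)$ lie in a fixed finite-dimensional space of analytic functions. The sublevel set estimate for such spaces (see \cite[Section 3]{KM98}) gives $\delta'>0$ such that, for all $t>0$,
\[
m\{z\in B:\|\Psi(z^{-1}sz)\|<t\Psi^*(s)\}\le Ct^{\delta'}.
\]

Now sample $y$ as $y_0z$, with $y_0\sim\mu$ and $z$ uniform in $B$. Then $\Lambda_y=z^{-1}\Lambda_{y_0}z$. With probability at least $1-\eps/2$ we have $\Lambda_{y_0}\cap B(\eps_0)=\{1\}$. In that case $\Lambda_{y_0}$ has at most $Ce^{6R}$ elements in $F_{5R+C}$, by volume comparison. By \eqref{eq:Psi} and the two estimates above, each non-trivial one violates the conclusion with probability at most $Ce^{\delta'(C-C_1)R}$. A union bound finishes the proof if $C_1$ is large.
\end{proof}

\subsection{Almost invariant measures}
We write $\nu g$ for the image of a measure $\nu$ under right multiplication by $g$. The total variation norm is $\|\nu\|_1:=\sup_{|\varphi|\le1}\nu(\varphi)$.

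\begin{lemma}\label{lm:folner}
For every $\zeta>0$ there is $C$ such that, for every $L\ge1$, some probability measure $\Phi$ on $P\cap F_{CL}$ satisfies $\|\Phi q-\Phi\|_1\le\zeta$ for all $q\in P\cap F_L$.
\end{lemma}

\begin{proof}
Write $q=n_0a_0m_0\in NAM$. The eigenvalues of $\Ad q$ and $\Ad a_0$ have the same moduli. Hence $\|\log a_0\|\le CL$, and then $\|\log n_0\|\le e^{CL}$. Let $\Phi$ be the law of $nam'$, with independent factors chosen as follows. The factor $m'$ is uniform in $M$, and $\log a$ is uniform in the ball of radius $C'L$ in $\mathfrak a$. Finally $n=a_*n_1a_*^{-1}$, where $n_1$ has a fixed continuous compactly supported density on $N$, and $a_*=\exp(C''LH)$ for a fixed interior point $H$ of $\mathfrak a^+$. Then
\[
nam'q=(nn')(aa_0)(m'm_0),\qquad n':=am'n_0(am')^{-1}.
\]
If $C'$ is large, the law of $(aa_0,m'm_0)$ is within $\zeta/2$ of that of $(a,m')$. If $C''$ is then large enough, $a_*^{-1}n'a_*$ is so close to $1$ that, given $(a,m')$, the law of $nn'$ is within $\zeta/2$ of that of $n$.
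\end{proof}

For a signed measure $\nu$ on $Y$, let $\|\nu\|_*$ be the supremum of $\nu(\varphi)$ over all $\varphi$ with $|\varphi|\le1$ and $|\varphi(yz)-\varphi(y)|\le d(1,z)$. For $\alpha\in\Delta$, define the compact set
\[
S_\alpha:=\big\{Z_1+Z_2\in\mathfrak g_{-\alpha}\oplus\mathfrak g_{-2\alpha}:1\le\max(\|Z_1\|,\|Z_2\|^{1/2})\le 3\big\}.
\]

\begin{lemma}\label{lm:almost}
There is $\zeta_0>0$, depending only on $G$, with the following property. Let $Z_\alpha\in S_\alpha$ for $\alpha\in\Delta$. Let $\nu$ be a probability measure on $Y$ supported in some $yF_L$, and suppose that $\|\nu g-\nu\|_*\le\zeta_0$ for all $g\in(P\cap F_1)\cup\{\exp Z_\alpha:\alpha\in\Delta\}$. Then $v\le2b(L+1)$.
\end{lemma}

\begin{proof}
The listed elements generate a subgroup that contains $P$, hence a standard parabolic subgroup. It contains every simple reflection, so it is $G$. Let $\eps'>0$. By compactness of $F_1Q\times\prod_\alpha S_\alpha$, there is $k$, independent of the $Z_\alpha$, such that every element of $F_1Q$ is within $\eps'/2$ of a word of length at most $k$ in these elements and their inverses. Right multiplication by $g$ increases $\|\cdot\|_*$ by a factor of at most $e^{|g|}$, and $\|\nu g-\nu g'\|_*\le d(g,g')$. So, if $\zeta_0$ is small in terms of $\eps'$,
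\begin{equation}\label{eq:weak}
\|\nu g-\nu\|_*\le\eps'\qquad(g\in F_1Q).
\end{equation}

Let $\eps>0$. Fix a probability measure $\phi$ on $F_1$ with smooth density. Choose another one, $\psi$, so concentrated near $1$ that $\|(\phi g)*\psi-\phi g\|_1\le\eps$ for all $g\in Q$. Smoothness gives $\|\nu'*\psi\|_1\le C_\psi\|\nu'\|_*$ for every signed measure $\nu'$ on $Y$. Since $\nu*\phi g$ is an average of translates of $\nu$ as in \eqref{eq:weak}, we get
\[
\|\nu*\phi g-\nu*\psi\|_1\le\eps+C_\psi\eps'\le2\eps\qquad(g\in Q)
\]
when $\eps'$ is small. Let $h$ be the density of $\nu*\phi$ with respect to $\mu$. Every element of $Q$ moves $h$ by at most $4\eps$ in $L^1(\mu)$, and so moves the unit vector $\sqrt h$ by at most $2\sqrt\eps$ in $L^2(\mu)$. For small $\eps$, Theorem~\ref{thm:facts}(3) gives $(\int\sqrt h\,d\mu)^2\ge1/2$. By Cauchy--Schwarz, $\mu(h>0)\ge1/2$. Finally, $h$ is supported in $yF_{L+1}$.
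\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}
Put $w(g):=\exp(-3\max(|g|-R,0))$ and $W:=\int w\,dm$. By Theorem~\ref{thm:facts}(1), $W\le Cb(R)$, and the integral of $w$ outside $F_{2R}$ is $o(W)$ as $R\to\infty$. Moreover,
\begin{equation}\label{eq:loglip}
|\log w(zgz')-\log w(g)|\le3|z|+3|z'|.
\end{equation}
For $x\in Y$, let $\Sigma(x,g):=\sum_{s\in\Lambda_x}w(sg)$. This is finite for almost every $g$ because $w$ is integrable, and then for every $g$ by \eqref{eq:loglip}.

Sample $x\sim\mu$ and, independently, $g$ with density $w/W$. Then choose $s\in\Lambda_x$ with probability $w(sg)/\Sigma(x,g)$, and put $g':=sg$. Thus $xg=xg'$. Since $\Sigma(x,sg)=\Sigma(x,g)$, the law of $(x,g,g')$ is symmetric in $g$ and $g'$. Let $\theta:=\mathbb P(s\ne1)$. We have
\[
m(xF_R)=\int_{F_R}\frac{dm(g)}{\#\{s\in\Lambda_x:sg\in F_R\}}\ge\int_{F_R}\frac{dm(g)}{\Sigma(x,g)}=\int_{F_R}\mathbb P(s=1\mid x,g)\,dm(g).
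\]
Hence $\int m(xF_R)\,d\mu\ge b(R)-\theta W\ge(1-C\theta)b(R)$, and the theorem follows from the next claim.

\begin{claim}
For every $\theta_*>0$ there are $R_0$ and $C$ such that $\theta\ge\theta_*$ and $R\ge R_0$ imply $\log v\le CR^{r/(r-1)}$.
\end{claim}

\begin{proof}
Let $\zeta>0$ be a small constant depending only on $G$, to be fixed in Step~4. Constants may depend on $\theta_*$ and $\zeta$ unless we say otherwise. In Steps~1--3 we fix $\alpha\in\Delta$.

\medskip
{\noindent\em Step 1} (Selecting a displacement). Almost surely $g,g'\in N^-P$. Define
\[
y:=xu(g),\qquad y':=xu(g'),\qquad h:=u(g)^{-1}u(g')\in N^-,\qquad q:=p(g)p(g')^{-1}\in P.
\]
Both $y$ and $y'$ have law $\mu$, and $xg=xg'$ gives
\begin{equation}\label{eq:two}
y'=yh=yq.
\end{equation}
Moreover, $hq^{-1}=u(g)^{-1}su(g)$ belongs to $\Lambda_y$, and $u(hq^{-1})=h$.

The points $gP$ and $g'P$ each have the $K$-invariant law on $G/P$. So there is a compact set $\Omega\subset N^-$ such that, for large $R$, the following hold together with probability at least $\theta_*/2$:
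\[
s\ne1,\qquad u(g),u(g')\in\Omega,\qquad |g|,|g'|\le2R,\qquad \|h_\alpha\|\ge e^{-C_1R}.
\]
The last condition comes from Lemma~\ref{lm:generic}, applied to $hq^{-1}$. On this event there is an integer $j$ with $|j|\le CR$ such that $h^{(j)}:=e^jh_\alpha+e^{2j}h_{2\alpha}$ lies in $S_\alpha$. By the pigeonhole principle, we can fix $j$ and $Z_\alpha\in S_\alpha$ such that the event holds together with $\|h^{(j)}-Z_\alpha\|\le\zeta$ with probability at least $c/R$.

Choose Lipschitz functions with values in $[0,1]$ as follows. The function $\chi_1$ equals $1$ on $[0,2R]$ and vanishes beyond $2R+1$. The function $\chi_2$ equals $1$ on $\Omega$ and has compact support in $N^-$. The function $\chi_3$ equals $1$ on $[0,\zeta]$ and vanishes beyond $2\zeta$. Their Lipschitz constants do not depend on $R$. Put
\[
\chi(g,g'):=\chi_1(|g|)\,\chi_1(|g'|)\,\chi_2(u(g))\,\chi_2(u(g'))\,\chi_3(\|h^{(j)}-Z_\alpha\|),
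\]
extended by zero outside $N^-P\times N^-P$. Then $\theta_0:=\mathbb E\chi(g,g')\ge c/R$. Multiplying either argument of $\chi$ by $z$, on the left or on the right, changes $\chi$ by at most $e^{CR}d(1,z)$.

\medskip
{\noindent\em Step 2} (Regularity). Let $D(y):=\mathbb E[\chi\mid y]$ and $D'(y'):=\mathbb E[\chi\mid y']$. These functions take values in $[0,1]$ and have mean $\theta_0$. Explicitly,
\[
D(y)=\frac1W\int f(yu(g)^{-1},g)\,w(g)\,dm(g),\qquad f(x,g):=\frac{\sum_{s\in\Lambda_x}w(sg)\chi(g,sg)}{\sum_{s\in\Lambda_x}w(sg)}.
\]
Only $g$ with $|g|\le2R+1$ and $u(g)$ in a fixed compact set contribute. Replacing $x$ by $xz$ replaces each $sg$ by $z^{-1}(sg)(g^{-1}zg)$. By \eqref{eq:loglip}, this changes each $\log w(sg)$ by at most $e^{CR}d(1,z)$, and the same bound holds for $\chi(g,sg)$. It follows that
\[
|D(yz)-D(y)|\le e^{CR}d(1,z).
\]
By symmetry this also holds for $D'$.

Convolving $D$ with a smooth bump function on $K$ of radius $e^{-CR}$ changes it by at most $e^{-2R}$ and makes its Sobolev norm at most $e^{CR}$. So Theorem~\ref{thm:facts}(4) gives $C_2$ such that, for large $R$,
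\begin{equation}\label{eq:cov}
\Big|\int D(ya)D(y)\,d\mu-\theta_0^2\Big|\le e^{-R}\qquad\text{whenever }|a|\ge C_2R.
\end{equation}
The same holds for $D'$.

\medskip
{\noindent\em Step 3} (Averaging along a wall). Let $n:=\lceil2/(\zeta^2\theta_0)\rceil\le CR$. Choose $a_1,\dots,a_n\in A$ with $\alpha(\log a_i)=-j$, such that the vectors $(\alpha'(\log a_i))_{\alpha'\in\Delta\setminus\{\alpha\}}$ are distinct points of
\[
C_3R\cdot\{1,\dots,\lceil n^{1/(r-1)}\rceil\}^{r-1}.
\]
Here we use $r\ge2$. If $C_3$ is large, then $|a_i^{-1}a_{i'}|\ge C_2R$ for $i\ne i'$, and every positive root that is not a multiple of $\alpha$ is at least $R$ on $\log a_i$. Also $|a_i|\le CR^{r/(r-1)}$.

Reweight the law of $(x,g,g')$ by $\chi/\theta_0$, choose $i$ uniformly and independently, and put
\[
\bar y:=ya_i^{-1},\qquad \bar y':=y'a_i^{-1},\qquad \bar h:=a_iha_i^{-1},\qquad \bar q:=a_iqa_i^{-1}.
\]
By \eqref{eq:two}, $\bar y'=\bar y\bar h=\bar y\bar q$. We have $\bar q\in P\cap F_L$ with $L:=CR^{r/(r-1)}$, where $C$ can be chosen independently of $\alpha$. The element $h$ lies in a fixed compact set. Conjugation by $a_i$ turns $h_\alpha+h_{2\alpha}$ into $h^{(j)}$ and shrinks all other components of $\log h$ by a factor of at least $e^{R}$. So, for large $R$,
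\begin{equation}\label{eq:close}
d(\bar h,\exp Z_\alpha)\le C_0\zeta,
\end{equation}
where $C_0$ depends only on $G$.

The density of $\bar y$ with respect to $\mu$ is $(n\theta_0)^{-1}\sum_iD(\,\cdot\,a_i)$. By \eqref{eq:cov}, its variance is at most
\[
\frac1{n\theta_0}+\frac{e^{-R}}{\theta_0^2}\le\zeta^2
\]
for large $R$. Thus the law of $\bar y$ is within $\zeta$ of $\mu$ in $\|\cdot\|_1$. The same holds for $\bar y'$.

\medskip
{\noindent\em Step 4} (An almost invariant measure). Take $\Phi$ from Lemma~\ref{lm:folner} for $\zeta$ and $L$. For $z\in Y$, let $\nu_z$ be the image of $\Phi$ under $p\mapsto zp$. Sample $p\sim\Phi$ independently of everything else, and put
\[
z:=\bar yp^{-1}=\bar y'(p\bar q)^{-1}.
\]
The laws of $(\bar y,p)$ and $(\bar y',p\bar q)$ are within $\zeta$ and $2\zeta$ of $\mu\otimes\Phi$, respectively. The map $(y,p)\mapsto(yp^{-1},p)$ preserves $\mu\otimes\Phi$. So the same bounds hold for $(z,p)$ and $(z,p\bar q)$.

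Let $(\varphi_z)_{z\in Y}$ be a measurable family of test functions for $\|\cdot\|_*$. Since $zp=\bar y$ and $zp\bar q=\bar y\bar h$, we obtain from \eqref{eq:close} that
\[
\int(\nu_z\exp Z_\alpha-\nu_z)(\varphi_z)\,d\mu(z)\le3\zeta+\mathbb E\big[\varphi_z(\bar y\exp Z_\alpha)-\varphi_z(\bar y\bar h)\big]\le(3+C_0)\zeta.
\]
A countable set of test functions suffices to compute $\|\cdot\|_*$, so
\[
\int\|\nu_z\exp Z_\alpha-\nu_z\|_*\,d\mu(z)\le(3+C_0)\zeta.
\]
Summing over $\alpha\in\Delta$, we find one $z$ for which all $r$ norms are at most $r(3+C_0)\zeta$. Also $\|\nu_zq-\nu_z\|_1\le\zeta$ for every $q\in P\cap F_1$. With $\zeta:=\zeta_0/(r(3+C_0))$, Lemma~\ref{lm:almost} applies to $\nu_z$, which is supported in $zF_{CL}$. Hence $\log v\le CL$, as claimed.
\end{proof}

\section{Walls and links}\label{sec:walls}

We now show that, at a very low intensity, most pairs of points are linked by steps shorter than their distance. Fix an integer $J\ge1$ and put $C_Q:=\max_{z\in Q}|z|$. For a scale $R$ and a constant $I>0$, define
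\begin{equation}\label{eq:param}
t:=2(r-1)\log R+2C_Q,\qquad \ell:=2R+2^{-J}t,\qquad \lambda_I:=\frac{I}{R^{r-1}b(R)}.
\end{equation}
For $g\in G$, let $\pi_I(g)$ be the probability that $x$ and $xg$ are \emph{not} linked through $\Pi$. Here $\Lambda x\sim\mu$, and $\Pi$ is an independent Poisson process of intensity $\lambda_Im$. We call $g$ \emph{$\sigma$-regular} if $\alpha(\kappa(g))\ge\sigma R$ for all $\alpha\in\Delta$.

The first lemma says that balls around separated points of a flat overlap little.

\begin{lemma}\label{lm:sites}
For every $\eps>0$ there is $c_\eps>0$ such that the following holds at good scales. If $n\le R^r$ and $a_1,\dots,a_n\in A$ satisfy $|a_i^{-1}a_{i'}|\ge1$ for $i\ne i'$, then
\[
\mu\Big\{y:m\Big(\bigcup_iya_iF_R\Big)\ge c_\eps nb(R)\Big\}\ge1-\eps.
\]
\end{lemma}

\begin{proof}
Write $B_i:=ya_iF_R$, $S_1:=\sum_im(B_i)$ and $S_2:=\sum_{i,i'}m(B_i\cap B_{i'})$. We have $S_1\le nb(R)$. By Theorem~\ref{thm:volume} and Markov's inequality, $S_1\ge nb(R)/2$ outside a set of measure $\eps/2$, at good scales.

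Since $F_R$ is symmetric, $z\in B_i$ if and only if $ya_i\in zF_R$. The set $zF_R$ is $K$-invariant and has $\mu$-measure at most $b(R)/v$. Apply Theorem~\ref{thm:facts}(4) to its indicator and integrate over $z$ with respect to $m$. This gives
\[
\int m(B_i\cap B_{i'})\,d\mu(y)\le Ce^{-\delta|a_i^{-1}a_{i'}|}b(R)+b(R)^2/v.
\]
At good scales $nb(R)\le v$, so $\int S_2\,d\mu\le Cnb(R)$. Hence $S_2\le2Cnb(R)/\eps$ outside a set of measure $\eps/2$. By Cauchy--Schwarz, $m(\bigcup_iB_i)\ge S_1^2/S_2$, and the lemma follows.
\end{proof}

\begin{proposition}[Linking through walls]\label{pr:link}
For every $0\le j\le J$ and $\sigma,\eps>0$ there is $I$ such that, at good scales, $\pi_I(g)\le\eps$ for all $\sigma$-regular $g$ with $|g|\le2R+2^{j-J}t$.
\end{proposition}

\begin{proof}
We use induction on $j$. If $j=0$, then $|g|\le\ell$. Since $g\ne1$, we have $yg\ne y$ for almost every $y\in Y$. So $x,xg$ is almost surely a step and $\pi_I(g)=0$.

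Assume the statement for $j<J$. Let $g=k\exp(H)k'$ be $\sigma$-regular, with $k,k'\in K$, $H=\kappa(g)$ and $|g|\le2R+2^{j+1-J}t$. The \emph{wall} of $g$ is
\[
\big\{H/2+\xi:\xi\in\ker\rho,\ |\alpha(\xi)|\le\sigma R/4\text{ for all }\alpha\in\Delta\big\}.
\]
It has dimension $r-1$. So it contains points $H_1,\dots,H_n$ whose exponentials are separated as in Lemma~\ref{lm:sites}, with $n=\lceil c_\sigma R^{r-1}\rceil$. Both $H_i$ and $H-H_i$ lie in $\mathfrak a^+$. Their exponentials are $\sigma/4$-regular and have length $|g|/2$. For $f\in F_R$, factor $g=g_1g_2$ with
\[
g_1:=k\exp(H_i)f,\qquad g_2:=f^{-1}\exp(H-H_i)k'.
\]
Then $|g_1|,|g_2|\le|g|/2+R\le2R+2^{j-J}t$.

Let $\Pi'$ and $\Pi''$ be independent Poisson processes of intensities $\lambda_{I'}m$ and $\lambda_{I''}m$. Call $(i,f)$ a \emph{candidate} if $xg_1\in\widetilde{\Pi'}$. Call a candidate \emph{successful} if $xg_1$ is linked through $\Pi''$ to both $x$ and $xg$. A successful candidate links $x$ to $xg$ through $\Pi'\cup\Pi''$.

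By Lemma~\ref{lm:sites}, the probability that there is no candidate is at most $\eps+\exp(-c_\eps c_\sigma I')$. Fix $I'$ so that this is at most $2\eps$. For large $R$, the expected number of candidates is $\lambda_{I'}nb(R)\le N':=2c_\sigma I'$. Put $\eps':=\eps/N'$.

Let $f$ be uniform in $F_R$. Its law is $K$-bi-invariant. By Theorem~\ref{thm:facts}(2), each of $g_1,g_2$ is $\sigma/8$-regular with probability at least $1-\eps'$ once $R$ is large. Choose $I''$ from the induction hypothesis for $\sigma/8$ and $\eps'$. For fixed $(i,f)$, the point $\Lambda xg_1$ has law $\mu$. So, by \eqref{eq:mecke}, the expected number of unsuccessful candidates is at most
\[
\lambda_{I'}\sum_{i=1}^n\int_{F_R}\big(\pi_{I''}(g_1)+\pi_{I''}(g_2)\big)\,dm(f)\le4\eps'N'=4\eps.
\]
Therefore $\pi_{I'+I''}(g)\le6\eps$. As $\eps$ was arbitrary, the induction is complete.
\end{proof}

\section{Property (T) and the invariant cluster}\label{sec:T}

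The following is the precise form of Theorem~\ref{intro:cluster}. The passage from local to global connectivity is the analogue of the long-range order threshold in \cite{GR25}.

\begin{theorem}[Sparse invariant cluster]\label{thm:cluster}
Let $0<\beta<\beta_r$. There is $v_0$ such that the following holds for every lattice $\Lambda$ of covolume $v\ge v_0$ and every measurable $T\subset Y$ with $m(T)\le1$. There are a finite set $\Pi\subset Y\setminus T$ and $\ell\le\log v$ such that $\mathcal G_\ell(\Pi)$ has a $\Lambda$-invariant cluster and at most $v/(\log v)^{1+\beta}$ orbits of edges.
\end{theorem}

\begin{proof}
Choose $J$ with $(3-2^{1-J})(r-1)^2/r>1+\beta$, and use the parameters \eqref{eq:param}. Let $\eps>0$ be a small constant depending only on $G$. Put
\[
R_1:=R+(r-1)\log R,\qquad R_2:=R_1+C_Q.
\]
Then $2R_2=2R+t$. By Theorem~\ref{thm:facts}(1), both $\lambda_Ib(R_1)$ and $\lambda_Ib(R_2)$ are comparable to $I$. Let $\Pi:=\Pi_0\cup\Pi_1$, where $\Pi_0$ and $\Pi_1$ are independent Poisson processes of intensities $\lambda_{I_0}m$ and $\lambda_{I_1}m$.

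\medskip
{\noindent\em Step 1} (Local connectivity). Call $x\in G$ \emph{good} if
\begin{itemize}
\item[(i)] $xF_{R_1}$ meets at least two $\Lambda$-orbits in $\widetilde{\Pi_0}$, and
\item[(ii)] any two points of $xF_{R_2}\cap\widetilde{\Pi_0}$ in different $\Lambda$-orbits are linked through $\Pi_1$.
\end{itemize}
This depends only on $y=\Lambda x$, which we sample from $\mu$. By Theorem~\ref{thm:volume}, at good scales $m(yF_{R_1})\ge b(R_1)/2$ with probability at least $1-\eps$. Fix $I_0$ so large that (i) fails with probability at most $2\eps$.

By \eqref{eq:mecke}, the probability that (ii) fails is at most $CI_0^2\,\mathbb E\,\pi_{I_1}(f^{-1}f')$, where $f,f'$ are independent and uniform in $F_{R_2}$. We have $|f^{-1}f'|\le2R+t$. By Theorem~\ref{thm:facts}(1) and (2), the probability that $f^{-1}f'$ is not $\sigma$-regular is arbitrarily small when $\sigma$ is small and $R$ is large. So Proposition~\ref{pr:link}, with $j=J$, gives $I_1$ such that (ii) fails with probability at most $\eps$ at good scales.

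Now fix $R:=c(\log v)^{1-1/r}$, with $c$ small enough for these statements to hold when $v$ is large. By Markov's inequality, with probability at least $3/4$ the points that are not good form a subset of $Y$ of $\mu$-measure at most $12\eps$.

\medskip
{\noindent\em Step 2} (Sparsity). Let $\lambda:=\lambda_{I_0+I_1}$. By the Mecke equation, the expected number of orbits of edges is at most
\[
\lambda^2vb(\ell)\le Cv\,\frac{R^{r-1}e^{2R}e^{2^{-J}t}}{R^{4(r-1)}e^{2R}}\le CvR^{-(3-2^{1-J})(r-1)}.
\]
By the choice of $J$, for large $v$ there are at most $v/(\log v)^{1+\beta}$ orbits of edges with probability at least $3/4$. Also $\ell\le\log v$, and $\Pi$ meets $T$ with probability at most $\lambda\le1/4$. Fix a realization for which the events of Steps~1 and~2 hold and $\Pi\cap T=\emptyset$.

\medskip
{\noindent\em Step 3} (Long-range order). Let $\mathcal C$ be the set of clusters of $\mathcal G_\ell(\Pi)$. If $x$ is good, then (i) and (ii) show that all of $xF_{R_2}\cap\widetilde{\Pi_0}$ lies in one cluster $\mathsf C(x)$. If $z\in Q$ and both $x$ and $xz$ are good, then $\mathsf C(x)=\mathsf C(xz)$, because $xzF_{R_1}\subset xF_{R_2}$.

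Consider the Hilbert space of $\Lambda$-equivariant measurable maps $\xi:G\to\ell^2(\mathcal C)$ with $\|\xi\|^2:=\int_Y\|\xi(x)\|^2\,d\mu<\infty$. The group $G$ acts on it unitarily by right translation. Define $\xi(x):=\mathbf 1_{\{\mathsf C(x)\}}$ for good $x$, and $\xi(x):=0$ otherwise. Then $\|z\xi-\xi\|^2\le24\eps$ for all $z\in Q$. For small $\eps$, Theorem~\ref{thm:facts}(3) gives an invariant vector within $1/4$ of $\xi$. An invariant vector is a constant map whose value $\xi_0\in\ell^2(\mathcal C)$ is fixed by $\Lambda$. So some good $x$ satisfies $\|\xi_0-\mathbf 1_{\{\mathsf C(x)\}}\|<1/2$. For $\gamma\in\Lambda$, the vectors $\mathbf 1_{\{\mathsf C(x)\}}$ and $\mathbf 1_{\{\gamma\mathsf C(x)\}}$ are then at distance less than $1$, so they are equal. Thus $\mathsf C(x)$ is $\Lambda$-invariant.
\end{proof}

\section{Subexponential lattice growth}\label{sec:count}

We encode a lattice by the quotient of its invariant cluster. The resulting bound is uniform in the ambient lattice.

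\begin{theorem}\label{thm:uniform}
Let $0<\beta<\beta_r$. There is $v_0$ such that, for all large $V$ and every lattice $\Gamma\subset G$, the subgroups of $\Gamma$ with covolume in $[v_0,V]$ form at most $\exp(V/(\log V)^\beta)$ conjugacy classes in $\Gamma$.
\end{theorem}

\begin{proof}
We may assume that $\Gamma$ has covolume at most $V$. Fix $\beta'\in(\beta,\beta_r)$ and take $v_0$ from Theorem~\ref{thm:cluster} for $\beta'$. Put $\eps:=V^{-2/\delta}$ and $E:=V/(\log V)^{1+\beta'}$. Call a point of $\Gamma\bs G$ \emph{thick} if its stabilizer meets $B(\eps)$ trivially. Choose a maximal $1$-separated set of thick points, and lift it to $x_1,\dots,x_n\in G$. The $\eps/2$-balls around these points are embedded and disjoint, so $n\le V^C$. For all $i,i'$, volume comparison also gives
\begin{equation}\label{eq:labels}
\#\{\gamma\in\Gamma:|x_i^{-1}\gamma x_{i'}|\le2\log V\}\le V^C.
\end{equation}

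Let $\Lambda\subset\Gamma$ have covolume $v\in[v_0,V]$. Let $T\subset Y$ be the preimage of the set of points that are not thick. By Theorem~\ref{thm:facts}(5), $m(T)\le Cv/V^2\le1$. Let $\mathsf C$ be the invariant cluster given by Theorem~\ref{thm:cluster}. The group $\Lambda$ acts on $\mathsf C$ freely and without inverting edges. For large $V$, the connected graph $\Lambda\bs\mathsf C$ has at most $E$ edges and at most $E+1$ vertices.

For each vertex $y$ of this graph, choose a lift $\tilde y\in\mathsf C$, an index $i(y)$ and $\gamma_y\in\Gamma$ with $d(\tilde y,\gamma_yx_{i(y)})\le1$. Orient the edges. An edge $e$ from $y$ to $y'$ lifts to an edge from $\tilde y$ to $\gamma_e\tilde y'$, with $\gamma_e\in\Lambda$. Give it the label $\gamma_y^{-1}\gamma_e\gamma_{y'}\in\Gamma$. Since $\ell+C\le2\log V$, this label belongs to the set in \eqref{eq:labels} for $i(y)$ and $i(y')$.

Fix a vertex $y_0$. A closed walk at $y_0$ lifts to a path from $\tilde y_0$ to $\gamma\tilde y_0$ for some $\gamma\in\Lambda$. The product of the labels along the walk, inverted on edges traversed backwards, is $\gamma_{y_0}^{-1}\gamma\gamma_{y_0}$. Every $\gamma\in\Lambda$ occurs, because $\mathsf C$ is connected and invariant. So the labelled graph determines $\Lambda$ up to conjugacy in $\Gamma$.

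After numbering the vertices, the labelled graph is a list of at most $E$ entries. Each entry consists of two vertices, two indices and a label, and has at most $V^C$ possible values. The number of lists is therefore at most $V^{CE}=\exp(CV/(\log V)^{\beta'})$. This is at most $\exp(V/(\log V)^\beta)$ for large $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{thm:uniform} with some $\beta'\in(\beta,\beta_r)$ to each maximal lattice. By Theorem~\ref{thm:facts}(6),
\[
L_G(V)\le L_G(v_0)+\exp\big((\log V)^2+V/(\log V)^{\beta'}\big).
\]
The first term is a finite constant by \cite{W72}, and the theorem follows.
\end{proof}

\section{Subgroup growth and locally symmetric spaces}\label{sec:cor}

In both proofs we apply the preceding results with an exponent $\beta'\in(\beta,\beta_r)$. This absorbs constant factors in the volume and polynomial factors in the count.

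\begin{proof}[Proof of Corollary~\ref{cor:subgroups}]
Let $Z$ be the center of the ambient group, and let $\bar\Gamma$ be the image of $\Gamma$ modulo $Z$. As $\Gamma$ is finitely generated, we may ignore subgroups whose image has covolume less than $v_0$. A subgroup of $\bar\Gamma$ of index at most $n$ has at most $n$ conjugates in $\bar\Gamma$. So Theorem~\ref{thm:uniform} leaves at most $\exp(Cn/(\log n)^{\beta'})$ possible images.

Each image is a quotient of the fundamental group of the graph $\Lambda\bs\mathsf C$ above, so it is generated by at most $Cn/(\log n)^{1+\beta'}$ elements. A subgroup of $\Gamma$ is determined by its intersection with $Z$ and by lifts of generators of its image. There are at most $|Z|$ choices for each lift, and the bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
The identity component $G$ of $\operatorname{Isom}(X)$ is as in Theorem~\ref{main} and has finite index $k$. We must count conjugacy classes of lattices $\Lambda\subset\operatorname{Isom}(X)$ with $\operatorname{vol}(\Lambda\bs X)\le v$. The lattice $\Lambda_0:=\Lambda\cap G$ has covolume at most $Cv$, so Theorem~\ref{main} bounds the number of choices for its conjugacy class. The normalizer of $\Lambda_0$ in $\operatorname{Isom}(X)$ is discrete by the Borel density theorem. It contains $\Lambda_0$ with index at most $Cv$, by the Kazhdan--Margulis theorem. Now $\Lambda/\Lambda_0$ is a subgroup of order at most $k$ of the quotient, which leaves at most $(Cv)^k$ choices.
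\end{proof}

\section{Closing remarks}\label{sec:closing}

The exponent $1-1/r$ in Theorem~\ref{thm:volume} comes from placing about $R$ points at mutual distance about $R$ in a wall of dimension $r-1$. We do not expect it to be sharp. A positive answer to the next question would raise $\beta_r$ to $3r-4$.

\begin{question}
Does Theorem~\ref{thm:volume} hold for all $R_0\le R\le c\log v$?
\end{question}

Our method saves only powers of $\log v$, since the scale $R$ cannot exceed the order of $\log v$. A substantially better bound seems to need a different description of lattices.

\begin{question}
Can one prove $L_G(v)\le\exp(v^{1-c})$ for some $c>0$ without the congruence subgroup property?
\end{question}

Finally, property~(T) is used in Sections~\ref{sec:volume}, \ref{sec:walls} and~\ref{sec:T}, while the walls exist for all semisimple groups of higher rank.

\begin{question}
Does the argument extend to irreducible lattices in products of rank one groups?
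\end{question}

\end{document}
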